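# Pick's theorem without the complete Pick property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the reproducing kernel Hilbert spaces in which Pick's interpolation theorem holds: they are exactly those with an inner–outer type factorization. Consequently the Toeplitz corona theorem, the column–row property, the factorization of weak products and Carleson's interpolation theorem, all known for complete Pick spaces, hold in every Pick space. For holomorphic kernels, the $s\times t$ Pick property is independent of $s$. We characterize the de Branges–Rovnyak spaces with this property and show by explicit examples that it becomes strictly stronger with each $t$. Finally, we construct a Pick space on the disc that is not a complete Pick space in any equivalent norm.

## 1. Introduction

Throughout, $k$ is a kernel without zeros on a set $\Omega$, whose matrices $(k(x_i,x_j))$ at distinct points are positive definite. Its Hilbert space is $H$, and $k_x=k(\cdot,x)$. For $X\subset\Omega$, the space $H_X$ has kernel $k|_{X\times X}$.

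Write $M_{s,t}$ for the $s\times t$ matrices and $M_t=M_{t,t}$. A function $W:X\to M_{s,t}$ is *contractive on $X$* if the multiplication operator $M_W:H_X^t\to H_X^s$ is a contraction. Equivalently,
$$(I-W(x)W(y)^*)\,k(x,y)\succeq0\quad\text{on }X.$$
The kernel has **property $P_{s,t}$** if every $M_{s,t}$-valued function that is contractive on a finite set extends to one that is contractive on $\Omega$. The *Pick property* is $P_{1,1}$. The *complete Pick property* is $P_{s,t}$ for all $s,t$.

### Known results

Complete Pick kernels were characterized by McCullough [M], Quiggin [Q1] and Agler–McCarthy [AM1]. It suffices to test rows of all lengths (see [K]). Chu [C] determined the de Branges–Rovnyak spaces with the complete Pick property. Ahmed, Das and Panja [ADP] extended this to other ambient spaces, and Luo and Rydhe [LR] proved the property for backward-shift-invariant spaces with a concave shift.

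Complete Pick spaces have a rich function theory. It includes the Leech and Toeplitz corona theorems [BTV], the Jury–Martin factorization [JM, AHMR2], the description of interpolating sequences [AHMR1], and Hartz's column–row theorem [H].

Much less is known about the Pick property itself. Agler and McCarthy [AM1] left the classification of Pick kernels open. Quiggin [Q2] found a Pick kernel on four points that is not complete, and Serra [S] gave further examples. I know of no earlier example that is holomorphic on a domain.

### New results

For a matrix $F$ with entries in $H$, put $\|F\|^2=\sum\|F_{ij}\|^2$.

**Theorem A.** *For each $t\ge1$ the following are equivalent.*

* **(a)** *$k$ has $P_{t,t}$.*
* **(b)** *$k$ has $P_{s,t}$ for every $s$.*
* **(c)** *If $A:\Omega\to M_{r,s}$ and $B:\Omega\to M_{r,t}$ satisfy $(A(x)A(y)^*-B(x)B(y)^*)k(x,y)\succeq0$, then $B=AW$ for a contractive $W:\Omega\to M_{s,t}$.*
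* **(d)** *Every $F\in H\otimes M_{s,t}$, $s\le\infty$, factors as $F=\Theta f$, where $\Theta:\Omega\to M_{s,t}$ is contractive, $f\in H\otimes M_t$ and $\|f\|=\|F\|$.*
* **(e)** *For every finite $X\subset\Omega$ and every $\chi:X\to M_t$, the eigenvectors for the lowest eigenvalue of $\operatorname{Re}M_\chi$ on $H_X^t$ have no common zero in $X$.*

*If $H$ consists of holomorphic functions on a connected complex manifold, these are also equivalent to*

* **(f)** *$k$ has $P_{1,t}$.*

Define the **Pick index** of $k$ as the supremum of the $t$ for which $P_{t,t}$ holds, and as $0$ if there is none. Padding with zeros shows that $P_{s,t}$ implies $P_{s',t'}$ for $s'\le s$ and $t'\le t$. So a holomorphic kernel has $P_{s,t}$ exactly when $t$ is at most its index. For non-holomorphic kernels and $t\geq2$, I do not know whether (f) implies (a).

**Corollary B.** *Suppose $k$ has the scalar Pick property.*

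1. *If $\big(\sum_{i=1}^s\varphi_i(x)\overline{\varphi_i(y)}-1\big)k(x,y)\succeq0$, then $\sum\varphi_i\psi_i=1$ for some contractive column $(\psi_i)$.*
2. *Every contractive column of multipliers is also a contractive row.*
3. *If $h=\sum f_ig_i$ with $\sum\|f_i\|\|g_i\|<\infty$, then $h=fg$ with $f,g\in H$ and $\|f\|\|g\|\le\sum\|f_i\|\|g_i\|$.*
4. *A sequence $(x_i)$ is interpolating for the multiplier algebra if and only if the Gram matrix $G$ of the vectors $k_{x_i}/\|k_{x_i}\|$ is bounded on $\ell^2$ and $\sup_{i\ne j}|G_{ij}|<1$.*

Now let $b:\mathbb D\to\mathbb D$ be holomorphic and not a finite Blaschke product. The de Branges–Rovnyak space $\mathcal H(b)$ has kernel
$$k^b(z,w)=\frac{1-b(z)\overline{b(w)}}{1-z\bar w},$$
which satisfies our standing assumptions. For $a\in\mathbb D$ define the Schur transform
$$b_a(z)=\frac{b(z)-b(a)}{1-\overline{b(a)}b(z)}\cdot\frac{1-\bar az}{z-a}.$$
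In this notation, Chu's theorem says that the index is infinite exactly when $b_0=g\circ b$ for some $g$ in the closed unit ball of $H^\infty$.

**Theorem C.** *Let $t\ge1$.*

1. *$\mathcal H(b)$ has Pick index at least $t$ if and only if*
$$\|b(T)\|<1\ \Longrightarrow\ \|b_a(T)\|\le1\ \text{ for all }a\in\mathbb D$$
*whenever $T$ is a square matrix with spectrum in $\mathbb D$ and at most $t$ singular values in $[1,\infty)$.*
2. *If $0<\alpha\le(24t+6)^{-2t-4}$ and $b(z)=\alpha z+\alpha^{t+1}z^{t+2}$, then $\mathcal H(b)$ has Pick index exactly $t$.*

For example, $\mathcal H(\alpha z+\alpha^2z^3)$ is a Pick space but not a complete Pick space when $0<\alpha\le30^{-6}$. Theorems A and C determine all implications among the matrix Pick properties of holomorphic kernels: **$P_{s,t}$ implies $P_{s',t'}$ if and only if $t'\le t$.**

The last theorem shows that Corollary B cannot be reduced to the complete case by renorming.

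**Theorem D.**

1. *A reproducing kernel Hilbert space that contains the constants, separates points and is closed under multiplication has an equivalent Hilbert norm with the Pick property.*
2. *There is a rotation-invariant Pick space of holomorphic functions on $\mathbb D$ that has no equivalent Hilbert norm with the complete Pick property.*

The main tool is Proposition 3. We define outer functions by maximizing the value at a base point subject to fixed moments. For complete Pick spaces this extremal problem appears in [AHMR2]. The Fock space methods available in that setting do not apply here, and we use a connectedness argument instead.

## 2. Outer functions on a finite set

In this section $t$ is fixed, $X$ has $n<\infty$ points, and $H=H_X$. We write $1_x$ for the indicator function of a point.

### Moments

For $\chi:X\to M_t$ let $R_\chi=\operatorname{Re}M_\chi$, acting on $H^t$. Then
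$$2\langle R_\chi k_yv,k_xw\rangle=k(x,y)\,\langle(\chi(x)+\chi(y)^*)v,w\rangle.\tag{1}$$
Hence $R_\chi=0$ exactly when $\chi$ is a skew-Hermitian constant, and the real vector space $\mathcal V=\{R_\chi\}$ has dimension $2nt^2-t^2$.

Let $\mathcal C$ be the cone of positive linear functionals on $\mathcal V$. Since $I\in\mathcal V$, these are the functionals $R\mapsto\operatorname{tr}(RD)$ with $D\ge0$. The interior $\mathcal C^\circ$ consists of those that are strictly positive at every nonzero $R\ge0$ in $\mathcal V$.

A *module* over $X$ is a finite-dimensional Hilbert space $\mathcal K$ with a unital representation of the algebra $\mathbb C^X$. The representation need not preserve adjoints. For a tuple $\xi=(\xi_1,\dots,\xi_t)\in\mathcal K^t$ and $\psi:X\to\mathbb C^t$, put
$$m_\xi(R_\chi)=\operatorname{Re}\langle\chi\xi,\xi\rangle,\qquad \xi\psi=\sum_j\psi_j\xi_j,\qquad Q_\xi(\psi)=\|\xi\psi\|^2 .$$
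Knowing the functional $m_\xi$ is the same as knowing all the *moments* $\langle\varphi\xi_j,\xi_i\rangle$, $\varphi\in\mathbb C^X$. In particular, $m_\xi$ is a linear function of the Hermitian form $Q_\xi$.

Call a module *admissible* if $m_\xi\in\mathcal C$ for all $\xi\in\mathcal K^t$. The modules $H^s$ and $\ell^2(X;\mathbb C^t)$, with pointwise multiplication, are admissible. So are direct sums of admissible modules.

We regard $F\in H\otimes M_{s,t}$ as the tuple of its columns in $H^s$, so that $F\psi$ is the matrix product. If $F^1,\dots,F^s\in H^t$ are its transposed rows, then
$$m_F(R)=\operatorname{tr}(RD_F),\qquad D_F=\sum_p\langle\,\cdot\,,F^p\rangle F^p .$$
Thus every element of $\mathcal C$ is some $m_F$. The form $Q_F$ depends only on $D_F$, and does so linearly.

**Lemma 1.** *If $\alpha$ is a linearly independent $t$-tuple in $\ell^2(X;\mathbb C^t)$, then $m_\alpha\in\mathcal C^\circ$. In particular, $\omega_x(R_\chi)=\operatorname{Re}\operatorname{tr}\chi(x)$ and $\omega=\sum_x\omega_x$ belong to $\mathcal C^\circ$.*

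*Proof.* We have $m_\alpha(R_\chi)=\sum_{y,p}\operatorname{Re}\langle\chi(y)\alpha^p(y),\alpha^p(y)\rangle$, where the transposed rows $\alpha^p(y)$ together span $\mathbb C^t$. Suppose $R_\chi\ge0$ and this sum is zero. For each $v=\alpha^p(y)$ we get $R_\chi k_yv=0$, so $\chi(x)v=-\chi(y)^*v$ for all $x$ by (1). Hence $\chi$ is a skew-Hermitian constant. For the last assertion take $\alpha=1_xI$ and $\alpha=I$. ∎

### The extremal problem

Fix $o\in X$ and let $E:H^t\to\mathbb C^t$ be evaluation at $o$. Consider the condition

> $(N_o)$ If $R\in\mathcal V$ is positive and singular, then some vector in $\ker R$ does not vanish at $o$.

Condition (e) says that $(N_o)$ holds for every finite $X$ and every $o\in X$.

**Lemma 2.** *Assume $(N_o)$ and let $m\in\mathcal C^\circ$. Among the operators $D\ge0$ representing $m$, a unique one, $D(m)$, maximizes $\det(EDE^*)$. It has rank $t$, satisfies $ED(m)E^*>0$, and depends continuously on $m$.*

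*Proof.* The representing operators form a compact convex set, since they have trace $m(I)$. This set contains a positive definite operator, because $m-\varepsilon\operatorname{tr}\in\mathcal C$ for small $\varepsilon>0$.

By strict concavity of $\log\det$, all maximizers give the same matrix $G=EDE^*>0$. By first-order optimality, they also maximize the linear functional $D\mapsto\operatorname{tr}(E^*G^{-1}ED)$. Duality for this strictly feasible semidefinite program gives $R\in\mathcal V$ with
$$R\ge E^*G^{-1}E,\qquad (R-E^*G^{-1}E)D=0$$
for every maximizer $D$.

By $(N_o)$, the operator $R$ is invertible. Hence $E$ is injective on $\ker(R-E^*G^{-1}E)$. A positive operator $D$ with range in that subspace is therefore determined by $EDE^*$ and has the same rank. This proves uniqueness and the rank assertion.

The maximum of $\log\det(EDE^*)$ is a finite concave function of $m\in\mathcal C^\circ$, so it is continuous. Thus, if $m_j\to m$, every limit point of the bounded sequence $D(m_j)$ is a maximizer for $m$, and equals $D(m)$. ∎

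Call $f\in H\otimes M_t$ **outer** if $m_f\in\mathcal C^\circ$ and $D_f=D(m_f)$. Every $m\in\mathcal C^\circ$ is $m_f$ for an outer $f$, and $Q_f$ then depends continuously on $m$. We record three facts.

* **(O1)** If $f$ is outer, then $f(o)$ is invertible. Indeed, $ED_fE^*$ is the transpose of $f(o)^*f(o)$.
* **(O2)** The outer functions form an open and closed subset of $\{f:m_f\in\mathcal C^\circ\}$. Closedness follows from continuity of $D(m)$. For openness, note that the positive operators of rank $t$ on $H^t$ form a manifold of real dimension $2nt^2-t^2=\dim\mathcal V$. The map $m\mapsto D(m)$ is a continuous injection of $\mathcal C^\circ$ into this manifold, so its range is open by invariance of domain.
* **(O3)** The function $f=(k_o/\|k_o\|)I$ is outer, with $m_f=\omega_o$. Indeed, any $D$ representing $\omega_o$ has trace $t$, so $\det(EDE^*)\le k(o,o)^t$ by the arithmetic–geometric mean inequality. Equality holds for $D_f$.

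**Proposition 3 (domination).** *Assume $(N_o)$ for one point $o\in X$. For every $m\in\mathcal C$ there is $f\in H\otimes M_t$ with $m_f=m$ such that*
$$Q_\xi\le Q_f$$
*for every tuple $\xi$ in an admissible module with $m_\xi=m$. If $m\in\mathcal C^\circ$, then any outer $f$ with $m_f=m$ has this property, and $f(x)$ is invertible for all $x\in X$.*

*Proof.* Consider tuples $\eta=\xi\oplus\sqrt\varepsilon\,I$ in $\mathcal K\oplus\ell^2(X;\mathbb C^t)$, where $\mathcal K$ is any admissible module and $\varepsilon>0$. Their forms
$$Q_\eta=Q_\xi+\varepsilon\|\cdot\|_{\ell^2}^2$$
make up a convex set $\mathcal P$, as one sees by taking direct sums.

We have $m_\eta=m_\xi+\varepsilon\omega\in\mathcal C^\circ$. Let $f$ be outer with $m_f=m_\eta$, and put $q=Q_f-Q_\eta$. This Hermitian form depends continuously on $Q_\eta\in\mathcal P$. Equality of moments says that the constant functions lie in the radical of $q$.

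*We claim that the radical contains nothing else.* Suppose it contains a nonconstant $\psi$, and let $N=\mathbb C^t+\mathbb C\psi$. Let $\alpha=(\alpha_1,\dots,\alpha_t)$ be any linearly independent tuple in $N$, viewed also as a matrix function with columns $\alpha_j$. Since $q(\varphi\alpha_j,\alpha_i)=0$ for all $\varphi\in\mathbb C^X$, the tuples $f\alpha=(f\alpha_j)_j$ and $\eta\alpha=(\eta\alpha_j)_j$ have the same moments. By Lemma 1,
$$m_{f\alpha}=m_{\xi\alpha}+\varepsilon m_\alpha\in\mathcal C^\circ .$$
The linearly independent $t$-tuples in the complex vector space $N$ form a connected set, which contains $\alpha=I$. By (O2), $f\alpha$ is outer for all of them. But we may choose $\alpha_1=\psi-\psi(o)$, and then $f(o)\alpha(o)$ is singular. This contradicts (O1) and proves the claim.

So $q$ is nondegenerate modulo constants, and its signature is constant on $\mathcal P$. To compute it, take $Q_\eta(\psi)=|\psi(o)|^2+\varepsilon\|\psi\|^2_{\ell^2}$ and let $\varepsilon\to0$. By (O3), $q$ tends to
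$$\frac{\|\psi k_o\|^2}{\|k_o\|^2}-|\psi(o)|^2=\frac{\|(\psi-\psi(o))k_o\|^2}{\|k_o\|^2}.$$
This is positive definite modulo constants, because $k_o$ has no zeros. Hence $q\ge0$ throughout $\mathcal P$.

Given $m\in\mathcal C$, choose outer $f_\varepsilon$ with moments $m+\varepsilon\omega$. Then $Q_{f_\varepsilon}\ge Q_\xi$ for every admissible $\xi$ with $m_\xi=m$. Any limit point $f$ as $\varepsilon\to0$ has the required property.

If $m\in\mathcal C^\circ$, this $f$ is outer by (O2), and all outer functions with these moments have the same form $Q_f$. Moreover, $m=m_F+\varepsilon\omega$ for some $F$ and some $\varepsilon>0$. Therefore $Q_f\ge\varepsilon\|\cdot\|_{\ell^2}^2$, and each $f(x)$ is invertible. ∎

Under $(N_o)$, apply the proposition to $m_F+\varepsilon\omega$ and put $\Theta=Ff^{-1}$. For every $F\in H\otimes M_{s,t}$ and $\delta>0$ we obtain
$$F=\Theta f,\quad \Theta\text{ contractive on }X,\quad f\text{ pointwise invertible},\quad \|f\|\le\|F\|+\delta.\tag{2}$$

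### Adding a point

Let $H_X^o=\{h\in H_X:h(o)=0\}$. This is a module over $S=X\setminus\{o\}$. Recall that minimal-norm extension identifies $H_S$ with $\operatorname{span}\{k_y:y\in S\}=\{1_o\}^\perp\subset H_X$.

**Lemma 4.** *Suppose $S\neq\emptyset$ satisfies $(N_y)$ for all $y\in S$, and $H_X^o$ is admissible over $S$. Then $X$ satisfies $(N_o)$.*

*Proof.* Suppose $R_\chi\ge0$ on $H_X^t$ has a nonzero kernel $\mathcal N$ whose elements all vanish at $o$. Let $F$ be a matrix function whose rows form a basis of $\mathcal N$. Its columns lie in a direct sum of copies of $H_X^o$, which is admissible over $S$. Proposition 3, applied on $S$, gives a dominating $f\in H_S\otimes M_t$ with the same moments as $F$.

Let $\tilde f$ be the minimal-norm extension of $f$ to $X$. Then
$$m_{\tilde f}(R_\chi)=m_f(R_{\chi|S})=m_F(R_\chi)=0.$$
So the rows of $\tilde f$ lie in $\mathcal N$, and $\tilde f(o)=0$. Thus $\tilde f$ is itself a tuple in the admissible module $(H_X^o)^t$, with the same moments as $f$. Domination gives
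$$\|\tilde f\psi\|_{H_X^t}\le\|f\psi\|_{H_S^t}\qquad(\psi:S\to\mathbb C^t).$$
Hence $\tilde f\psi$ is the minimal-norm extension of $f\psi$. Taking $\psi=1_yv$, we find that $1_y\perp1_o$ in $H_X$ whenever $f(y)\ne0$.

This cannot hold for all $y\in S$, since $1_o$ would then be a multiple of the zero-free function $k_o$. So $f(y)=0$ for some $y\in S$. Since $Q_F\le Q_f$, also $F(y)=0$. Thus all of $\mathcal N$ vanishes at $y$.

The operator $R_{\chi|S}$ is a compression of $R_\chi\geq 0$. Its null vectors are therefore restrictions of elements of $\mathcal N$, and they vanish at $y$. It is singular, since it annihilates the rows of $f\ne0$. This contradicts $(N_y)$ on $S$. ∎

## 3. Proof of Theorem A

We include one more equivalent condition:

* **(a′)** For every finite nonempty $S$ and every $o\notin S$, the module $H^o_{S\cup\{o\}}$ is admissible over $S$.

**(a) ⇒ (a′).** If $R_\chi\ge0$ on $H_S^t$, then $W=(\chi-I)(\chi+I)^{-1}$ is contractive on $S$. Extend it contractively to $X=S\cup\{o\}$. It is then a contraction on the invariant subspace $(H_X^o)^t$. Hence $\chi$ has positive real part there.

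**(a′) ⇒ (e).** One-point sets satisfy $(N_o)$ trivially. Use Lemma 4 and induction on $|X|$.

**(e) ⇒ (c).** By Tychonoff's theorem it suffices to find $W$ on each finite set $X$. There, Douglas's lemma gives a contraction $C:H_X^t\to H_X^s$ with $M_B=M_AC$. Applied pointwise, it also gives a function $W_0$ with $AW_0=B$. We must show that $M_{W_0}$ has distance at most $1$ from the finite-dimensional space $\mathcal J=\{M_W:AW=0\}$.

Let $\Lambda$ be a functional of norm at most $1$ on $B(H_X^t,H_X^s)$ that annihilates $\mathcal J$. By the singular value decomposition,
$$\Lambda(M_W)=\sum_p\langle WF^p,G^p\rangle=\langle FW^{\mathsf T},G\rangle$$
for matrix functions $F,G$ with $\|F\|,\|G\|\le1$. Factor $F=\Theta f$ as in (2), and let $g$ be obtained by applying $M_\Theta^*$ to each column of $G$. Then $\|g\|\le1$ and
$$\Lambda(M_W)=\sum_{p=1}^t\langle Wf^p,g^p\rangle .$$

Since $f$ is pointwise invertible, any $h_1,\dots,h_t\in\ker M_A$ can be written as $h_p=Wf^p$ with $AW=0$. Hence each $g^p$ is orthogonal to $\ker M_A$. As $W_0f^p-Cf^p\in\ker M_A$, we get
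$$|\Lambda(M_{W_0})|=\Big|\sum_p\langle Cf^p,g^p\rangle\Big|\le1+\delta .$$
Let $\delta\to0$ and apply the Hahn–Banach theorem.

**(c) ⇒ (b) ⇒ (a).** For the first implication, take $(A,B)=(I,W)$ on the given finite set and $(0,0)$ elsewhere. The second is trivial.

**(e) ⇒ (d).** Apply (2) to $F|_X$ for each finite $X$ and each $\delta>0$. This is legitimate for $s=\infty$ too, since the columns of $F|_X$ take values in a finite-dimensional space. Pass to a subnet along which $f$ converges pointwise and $\Theta$ converges pointwise weakly. In the limit, $\Theta$ is contractive on $\Omega$, $F=\Theta f$ and $\|f\|\le\|F\|$. The reverse inequality is automatic.

**(d) ⇒ (e).** Suppose $(N_o)$ fails on $X$. Then there is $R\in\mathcal V$ with $R\ge0$ and $0\ne\ker R\subset\ker E$. Let $R^\dagger$ be its Moore–Penrose inverse. Since $\operatorname{ran}E^*\subset\operatorname{ran}R$, the matrix $G=ER^\dagger E^*$ is positive definite, and
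$$R'=R-E^*G^{-1}E\ge0 .$$
The kernel of $R'$ contains $\ker R\oplus\operatorname{ran}(R^\dagger E^*)$. Let the rows of $F$ be a basis of $\ker R'$. There are more than $t$ of them, and $F(o)$ has rank $t$.

Apply (d) to the minimal-norm extension of $F$ and restrict to $X$. We get $F=\Theta f$ on $X$ with $\|f\|=\|F\|$. Thus $M_\Theta^*M_\Theta$ fixes the columns of $f$, which implies $m_f=m_F$. Consequently
$$\operatorname{tr}(G^{-1}ED_fE^*)\le m_f(R)=m_F(R)=\operatorname{tr}(G^{-1}ED_FE^*).$$
On the other hand, $F(o)^*F(o)\le f(o)^*f(o)$. These two matrices must therefore be equal, and $\Theta(o)$ is an isometry.

The positive kernel $(I-\Theta(x)\Theta(y)^*)k(x,y)$ annihilates $\operatorname{ran}\Theta(o)$ at $(o,o)$, and hence at every $(x,o)$. This gives $\Theta(x)=\Theta(o)$ for all $x$. So the rows of $F$ lie in the span of the $t$ rows of $f$, a contradiction.

This proves the equivalence of (a)–(e) and (a′).

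**Remark 5.** The proof of (e) ⇒ (c) needs only that $(N_o)$ holds for one fixed $o\in\Omega$ and all finite sets containing it.

### The holomorphic case

Clearly (b) implies (f). For the converse, assume that $H$ consists of holomorphic functions on a connected manifold and has $P_{1,t}$. Multipliers are then holomorphic, since $k_x$ has no zeros.

**Lemma 6.** *Let $X$ be finite, $x\in X$, and $V:X\to M_{1,t}$. Suppose that for some $c>0$,*
$$\|h\|^2-\|Vh\|^2\ge c|h(x)|^2\qquad(h\in H_X^t).$$
*Then $\|M_V\|<1$.*

*Proof.* The hypothesis passes to subsets containing $x$, by minimal-norm extension. Take a counterexample with $|X|$ minimal. Clearly $|X|\ge2$.

Choose $y\ne x$ in $X$. By minimality, $\ker(I-M_VM_V^*)$ meets the hyperplane $\operatorname{span}\{k_z:z\ne y\}$ trivially. So this kernel is spanned by one unit vector $g$. Put $h=M_V^*g$. Then $\|h\|=1$, $Vh=g$ and $h(x)=0$.

Let $Y=X\setminus\{x\}$. The restriction $V|_Y$ has multiplier norm $1$. Otherwise $P_{1,t}$ would give an extension to $X$ of norm less than $1$, and this extension would still map $h$ to $g$. It follows that $g\in\operatorname{span}\{k_z:z\in Y\}$.

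For a constant row $v$, the operator $M_{1_xv}$ annihilates $h$, and its adjoint annihilates $g$. Also, $M_V$ maps $h^\perp$ into $g^\perp$ with norm less than $1$. So $V+1_xv$ is contractive on $X$ for all small $v$. By $P_{1,t}$, it has a contractive extension $U_v$ to $\Omega$.

Regard $g$ and $h$, which are finite combinations of kernel functions at points of $Y$, as functions on $\Omega$. We have $M_{U_v}^*g=h$ and $\|h\|=\|g\|$, so $U_vh=g$ on $\Omega$. Choose $z_j\to x$ with $h(z_j)\ne0$ and $h(z_j)/|h(z_j)|\to w$. Then
$$(V(x)+v)w=\lim_j\frac{g(z_j)}{|h(z_j)|}$$
for all small $v$. This is impossible, because $w\neq0$ and the right side does not depend on $v$. ∎

**(f) ⇒ (e).** We use induction on $|X|$. Write $X=S\cup\{o\}$, and assume that $S$ satisfies $(N_y)$ for all $y\in S$. By Lemma 4, it suffices to show that $H_X^o$ is admissible over $S$. Suppose it is not. All moments below are taken over $S$.

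Fix $x\in S$. Minimize $m_\xi(R)$ over unit vectors $\xi\in(H_X^o)^t$ and positive $R\in\mathcal V$ with $\omega_x(R)=1$. This is a compact set by Lemma 1. The minimum is some $-\lambda<0$, attained at a pair $(\xi,R_\chi)$. Optimality in each variable gives
$$(\operatorname{Re}\chi)\xi=-\lambda\xi,\qquad m_\xi+\lambda\omega_x\in\mathcal C,\qquad (m_\xi+\lambda\omega_x)(R_\chi)=0.\tag{3}$$
Here $\operatorname{Re}\chi$ means the real part of the operator by which $\chi$ acts.

For $0\le\tau<1$, the functional $\tau^2m_\xi+\lambda\omega_x$ lies in $\mathcal C^\circ$. Let $f_\tau$ be outer on $S$ with these moments, using $x$ as the base point. Set
$$q_\tau(\psi)=\|f_\tau\psi\|^2-\tau^2\|\xi\psi\|^2-\lambda|\psi(x)|^2 .$$
This form is continuous in $\tau$ and has the constants in its radical. By (O3), $q_0$ is positive definite modulo constants.

Suppose this positive definiteness first fails at some $\tau<1$. Then $q_\tau\ge0$, and $q_\tau(\psi_0)=0$ for some $\psi_0\ne0$ with $\psi_0(x)=0$. View $\xi$ as a row, and define $V=\tau\xi f_\tau^{-1}$ on $S$ and $V(o)=0$. For $h\in H_X^t$, write $h|_S=f_\tau\psi$. Then, for a fixed $c>0$,
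$$\|h\|^2-\|Vh\|^2\ge q_\tau(\psi)+\lambda|\psi(x)|^2\ge c|h(x)|^2 .$$
The left side vanishes when $h$ is the minimal-norm extension of $f_\tau\psi_0$. This contradicts Lemma 6.

Hence $q_\tau\ge0$ for all $\tau<1$. Let $f$ be a limit point of $f_\tau$ as $\tau\to1$, and let $\eta=\xi\oplus\sqrt\lambda\,1_xI$, a tuple in $H_X^o\oplus\ell^2(S;\mathbb C^t)$. Then $m_f=m_\eta$ and $Q_\eta\le Q_f$. For any tuple $\zeta$ put
$$J(\zeta)=\|\chi\zeta\|^2+m_\zeta(R_{\chi^2})=2\operatorname{Re}\langle\chi\zeta,(\operatorname{Re}\chi)\zeta\rangle .$$
Since $\|\chi\zeta\|^2$ is the sum of the values of $Q_\zeta$ on the rows of $\chi$, we have $J(\eta)\le J(f)$.

By (3), $R_\chi$ annihilates the rows of $f$, so $J(f)=0$. But (3) also gives
$$J(\eta)=2\lambda^2+2\lambda\operatorname{tr}\big((\operatorname{Re}\chi(x))^2\big)>0 .$$
This contradiction completes the proof of Theorem A. ∎

## 4. Proof of Corollary B

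**(1)** This is (c) with $r=t=1$.

**(2)** It suffices to treat a finite contractive column $(\varphi_i)$ on a finite set $X$. Take transposes with respect to an orthonormal basis of $H_X$. The map $\varphi\mapsto M_\varphi^{\mathsf T}$ is a representation, because $\mathbb C^X$ is commutative. It is admissible for $t=1$, because transposition preserves positivity.

For each vector $\xi$, Proposition 3 therefore gives $f\in H_X$ with
$$\sum_i\|M_{\varphi_i}^{\mathsf T}\xi\|^2\le\sum_i\|\varphi_if\|^2\le\|f\|^2=\|\xi\|^2 .$$
The column $(M_{\varphi_i}^{\mathsf T})$ is the transpose of the row $(M_{\varphi_i})$, so the row is contractive.

The remaining two deductions follow [JM] and [AHMR1, H], respectively.

**(3)** Discard zero terms and rescale so that $\|f_i\|=\|g_i\|$. By (d), $f_i=\theta_if$ with $(\theta_i)$ a contractive column and $\|f\|^2=\sum\|f_i\|^2$. By part (2), $g=\sum\theta_ig_i$ satisfies $\|g\|^2\le\sum\|g_i\|^2$. Clearly $h=fg$.

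**(4)** Put $\hat k_i=k_{x_i}/\|k_{x_i}\|$. In a Pick space, a sequence is interpolating for the multipliers exactly when $(\hat k_i)$ is a Riesz sequence (Marshall–Sundberg; see [AM2, Chapter 9]). So it remains to deduce a lower Riesz bound from the two stated conditions.

Two-point interpolation gives contractive multipliers $\varphi_{ij}$ with $\varphi_{ij}(x_j)=0$ and $|\varphi_{ij}(x_i)|^2=1-|G_{ij}|^2$. The hypotheses imply
$$c=\inf_i\prod_{j\ne i}(1-|G_{ij}|^2)>0.$$
On any finite subset $X$ of the sequence, products of the $\varphi_{ij}$ show that $P_i=M_{1_{x_i}}$ has norm at most $c^{-1/2}$. Since $\|P_ih\|=\|P_i\|\,|\langle h,\hat k_i\rangle|$, the column $(P_i)$ has squared norm at most $\|G\|/c$. By part (2), so does the row. Applying its adjoint to $\sum a_i\hat k_i$ gives
$$\sum|a_i|^2\le\frac{\|G\|}{c}\,\Big\|\sum a_i\hat k_i\Big\|^2 .\qquad∎$$

## 5. Proof of Theorem C

A direct calculation shows that $\{h\in\mathcal H(b):h(a)=0\}$ has kernel
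$$k^b(z,w)-\frac{k^b(z,a)k^b(a,w)}{k^b(a,a)}=u(z)\overline{u(w)}\,k^{b_a}(z,w),\tag{4}$$
where
$$u(z)=\frac{z-a}{1-\bar az}\cdot\frac{1-\overline{b(a)}b(z)}{\sqrt{1-|b(a)|^2}}.$$

### The criterion

*Sufficiency.* We verify (a′). Let $S$ be finite and $a\notin S$. Suppose $R_\chi\ge0$ on $S$, and put $L(z,w)=\chi(z)+\chi(w)^*$. Then $Lk^b\succeq0$ by (1). Multiplying by the positive kernel $(1-b(z)\overline{b(w)})^{-1}$ shows that, for $\varepsilon>0$,
$$K(z,w)=\frac{L(z,w)}{1-z\bar w}+\varepsilon\delta_{zw}I$$
is a positive definite matrix-valued kernel on $S$.

Let $T$ be multiplication by $z$ on the Hilbert space of $K$. Its spectrum is $S$. For $v=\sum_wK(\cdot,w)c_w$ and holomorphic $\varphi$,
$$\|v\|^2-\|\varphi(T)^*v\|^2=\sum_{z,w}\big(1-\varphi(z)\overline{\varphi(w)}\big)\langle K(z,w)c_w,c_z\rangle .$$
For $\varphi=b$ this form is positive definite, so $\|b(T)\|<1$. For $\varphi(z)=z$ it is positive definite on the codimension-$t$ subspace $\sum c_w=0$, where the contribution of $L$ vanishes. So $T$ has at most $t$ singular values in $[1,\infty)$.

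By hypothesis, $\|b_a(T)\|\le1$. Taking $\varphi=b_a$ and letting $\varepsilon\to0$ gives $Lk^{b_a}\succeq0$ on $S$. By (4), this proves (a′).

*Necessity.* The hypotheses on $T$, including $\|b(T)\|<1$, are open conditions. We may therefore assume that $T$ has distinct eigenvalues $z_i$. Choose a basis with $T^*v_i=\bar z_iv_i$.

Write $I-TT^*=CC^*-DD^*$, where $D$ has $t$ columns, and put $A_i=v_i^*C$ and $B_i=v_i^*D$. For holomorphic $\varphi$,
$$v_i^*\big(I-\varphi(T)\varphi(T)^*\big)v_j=(A_iA_j^*-B_iB_j^*)\,k^\varphi(z_i,z_j).\tag{5}$$
For $\varphi=b$ this matrix is positive. Apply Theorem A(c), with $A$ and $B$ zero away from the points $z_i$. We get a contractive multiplier $W$ of $\mathcal H(b)$ with $B_i=A_iW(z_i)$.

This multiplier is also contractive on the functions vanishing at $a$. By (4) and continuity, $(I-W(z)W(w)^*)k^{b_a}(z,w)\succeq0$ on $\mathbb D$. Hence (5) is positive for $\varphi=b_a$, which means $\|b_a(T)\|\le1$. ∎

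### The examples

**Lemma 7.** *Let $T$ be a matrix with spectrum in $\mathbb D$ and $\|T\|\le M$. Suppose $\|Tv\|\le\|v\|$ on a subspace $\mathcal L$ of codimension at most $t$. Then*
$$\|T^j\|\le2(8t+2)^j(1+M)^{t+1/2}\qquad(j\ge0).$$

*Proof.* Let $\Pi$ be the orthogonal projection onto $\mathcal L^\perp$. Then $T_0=T(I-\Pi)$ is a contraction. For $|\lambda|\le\frac12$,
$$I-\lambda T=(I-\lambda T_0)(I-A),\qquad A=\lambda(I-\lambda T_0)^{-1}T\Pi,\qquad\|A\|\le M .$$
The holomorphic function $\Gamma(\lambda)=\det(I-A)=\det(I-\Pi A\Pi)$ has no zeros there. It satisfies $\Gamma(0)=1$ and $|\Gamma|\le(1+M)^t$.

Apply Harnack's inequality to $t\log(1+M)-\log|\Gamma|$. On the circle $|\lambda|=1/(8t+2)$ the Harnack constant is $1+1/(2t)$, so $|\Gamma|\ge(1+M)^{-1/2}$ on that circle.

Since $|\Gamma|$ is a product of singular values, the inverse of $I-\Pi A\Pi$ on $\operatorname{ran}\Pi$ has norm at most $(1+M)^{t-1/2}$. The identity
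$$(I-A)^{-1}=I+A(I-\Pi A\Pi)^{-1}\Pi$$
then gives $\|(I-\lambda T)^{-1}\|\le2(1+M)^{t+1/2}$ on the circle. Cauchy's estimate finishes the proof. ∎

Let $b(z)=\alpha z+\alpha^{t+1}z^{t+2}$ and $p=8t+2$, so that $\alpha^{1/2}\le(3p)^{-t-2}$. If $T$ is as in Lemma 7 with $M=2/\alpha$, then $1+M\le 3/\alpha$ and
$$\alpha^{t+1}\|T^j\|\le2\cdot3^{t+1/2}p^j\alpha^{1/2}\le\tfrac12\,p^{\,j-t-2}.\tag{6}$$

*The index is at least $t$.* Let $T$ be as in the criterion, with $\|b(T)\|<1$. It is contractive on a subspace $\mathcal L$ of codimension at most $t$. We first show that $\|T\|\le2/\alpha$. Consider the Hilbert norms
$$\|v\|_\tau^2=(1-\tau)\|v\|^2+\tau\sum_{j\ge0}\|T^jv\|^2,\qquad0\le\tau\le1 .$$
For $\tau=1$, the operator $T$ is a contraction, and hence so is $b(T)$. Therefore, for every $\tau$, the operator $b(T)$ is a contraction and $T$ is contractive on $\mathcal L$.

If $\|T\|_0>2/\alpha$, then $\|T\|_\tau=2/\alpha$ for some $\tau$. In that norm, (6) gives
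$$2=\|\alpha T\|_\tau\le\|b(T)\|_\tau+\alpha^{t+1}\|T^{t+2}\|_\tau\le\tfrac32,$$
a contradiction. So (6) holds in the original norm.

Put
$$d_a(z)=\frac{b(z)-b(a)}{z-a}=\alpha+\alpha^{t+1}\sum_{j=0}^{t+1}a^{t+1-j}z^j .$$
By (6), $\|d_a(T)\|\le\alpha+\frac1{2(p-1)}<\frac14$. Since $1-\bar az=(1-|a|^2)-\bar a(z-a)$,
$$b_a=(1-|a|^2)\frac{d_a}{1-\overline{b(a)}b}-\bar a\,\frac{b-b(a)}{1-\overline{b(a)}b}.$$
We have $|b(a)|\le\frac12$, and disc automorphisms map contractions to contractions. Hence
$$\|b_a(T)\|\le\tfrac12(1-|a|^2)+|a|\le1 .$$

*The index is less than $t+1$.* Let $Z$ be the nilpotent Jordan block of size $t+2$, and let $T=rZ/\alpha$ with $0<r<1$. Then $T$ has rank $t+1$, and $b(T)=rZ$ has norm less than $1$. However,
$$\|b_0(T)\|=\|\alpha I+r^{t+1}Z^{t+1}\|\ge(\alpha^2+r^{2t+2})^{1/2}>1$$
for $r$ close to $1$. ∎

## 6. Proof of Theorem D

### Part (1)

Fix $o\in\Omega$ and let $H^o$ be the subspace of functions vanishing at $o$. Multiplication is a bounded bilinear map, by the closed graph theorem and uniform boundedness. Rescale the norm of $H^o$ so that
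$$\|\varphi h\|\le\tfrac13\|\varphi\|\|h\|\qquad(\varphi,h\in H^o),\tag{7}$$
and put $\|c+h\|^2=|c|^2+\|h\|^2$ for constants $c$.

Applying (7) to powers of $h$ gives $|h(x)|\le\|h\|/3$. So the new kernel satisfies $|k-1|\le1/9$ and has no zeros. Its matrices are positive definite, since a unital algebra that separates points interpolates arbitrary values on finite sets.

By Remark 5, it suffices to verify $(N_o)$ with $t=1$ on each finite $X\ni o$. The space $H_X=\mathbb C\oplus H_X^o$ inherits (7). Let $R_\chi\ge0$ be nonzero. By Lemma 1, $\operatorname{Re}\chi(o)>0$, so we may normalize $\chi=1+\varphi$ with $\varphi\in H_X^o$. For unit vectors $h\in H_X^o$,
$$\langle R_\chi1,1\rangle=1,\qquad\langle R_\chi1,h\rangle=\tfrac12\langle\varphi,h\rangle,\qquad|\langle R_\chi h,h\rangle-1|\le\tfrac13\|\varphi\| .$$
The Cauchy–Schwarz inequality for $R_\chi$ gives $\|\varphi\|^2/4\le1+\|\varphi\|/3$, and hence $\|\varphi\|<3$. Thus $R_\chi$ is positive definite on $H_X^o$. This proves $(N_o)$. ∎

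### Part (2)

For positive weights $(w_n)_{n\ge1}$ put
$$\rho_n=\frac1{w_n}\sum_{0<j<n}w_jw_{n-j}.$$
Boundedness of $\rho_n$ is the usual sufficient condition for a weighted space of power series to be an algebra. It is not necessary (see [F]). We construct an algebra in which $\rho_n$ has large jumps.

*Construction of the weights.* Let
$$\Phi(u)=\tfrac12(1-\sqrt{1-4u})=u+u^2+2u^3+\cdots.$$
Suppose $\sigma(x)=\sum_{n\ge1}\sigma_nx^n$ has nonnegative coefficients, with $\sigma_1>0$ and $\sigma(1)\le\frac14$. Write $\Phi(\sigma(x))=\sum a_nx^n$. Since $\Phi=u+\Phi^2$,
$$a_n>0,\qquad\sum a_n\le\tfrac12,\qquad a_n\ge\sum_{0<j<n}a_ja_{n-j}.$$
Put $\mu_n=\max_{0<j<n}a_ja_{n-j}$.

Suppose $\sigma(1)<\frac14$ and $d\ge2$. We claim that we can add $c(x^L+x^{2L}+\dots+x^{dL})$ to $\sigma$, with $c>0$ small and $L$ arbitrarily large, so that $\sigma(1)<\frac14$ still holds and the new coefficients satisfy
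$$a_{jL}\,a_{(d-j)L}\ge\tfrac12\mu_{dL}\qquad(0<j<d).\tag{8}$$

To see this, write
$$\Phi\big(\sigma(x)+c(y+\dots+y^d)\big)=\sum a_{ij}x^iy^j.$$
Fix $c$ so small that $\sigma(1)+cd<\frac14$ and $c\le a_{0j}\le1.1c$ for $1\le j\le d$. The $a_{ij}$ are nonnegative and summable. Substitute $y=x^L$ and let $L\to\infty$. Then $a_{jL}\ge a_{0j}$ and $a_{jL}\to a_{0j}$. If $L\nmid n$, one of $n$ and $dL-n$ has remainder at least $L/2$ modulo $L$, so
$$a_na_{dL-n}\le\sum_{i\ge L/2}\sum_ja_{ij}\longrightarrow0.$$
Thus $\mu_{dL}\le2c^2$ for large $L$, which proves (8).

Start from $\sigma=x/8$ and repeat this step with parameters $d_m,L_m$. Put $N_m=d_mL_m$, and require $d_m>2^{m+1}$ and $L_m>N_{m-1}$. Step $m$ does not change the coefficients of index at most $N_{m-1}$. Using the limiting coefficients, define
$$w_{N_m}=2^m\mu_{N_m},\qquad w_n=a_n\ \text{ for all other }n .$$
By (8), $w_n\le a_n$ for all $n$. Consequently
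$$\rho_n\le1\quad(n\notin\{N_m\}),\qquad\rho_{N_m}\ge\frac{d_m-1}{2^{m+1}} .$$
The numbers $\rho_{N_1},\dots,\rho_{N_{m-1}}$ are fixed before $d_m$ is chosen. So we can also arrange that
$$\rho_{N_m}\ge mB_m,\qquad B_m=2+\max_{n<N_m}\rho_n.\tag{9}$$

*The Pick property.* Give power series vanishing at $0$ the norm $\|h\|_w^2=\sum|h_n|^2/w_n$. By Cauchy–Schwarz, the indices outside $\{N_m\}$ contribute at most $\|\varphi\|_w^2\|h\|_w^2$ to $\|\varphi h\|_w^2$. Also,
$$|(\varphi h)_{N_m}|^2\le\mu_{N_m}\|\varphi\|_w^2\|h\|_w^2,$$
so the index $N_m$ contributes at most $2^{-m}\|\varphi\|_w^2\|h\|_w^2$. Therefore $\|\varphi h\|_w\le\sqrt2\,\|\varphi\|_w\|h\|_w$.

It follows that the space $H$ with kernel
$$k(z,\zeta)=1+\sum_{n\ge1}\kappa_n(z\bar\zeta)^n,\qquad\kappa_n=w_n/18,$$
satisfies (7) with $o=0$. By the proof of part (1), it is a Pick space on $\mathbb D$.

*No equivalent norm is complete Pick.* Suppose one is. Then there is a constant $C$ such that, in the original norm, every row $V$ that is contractive on a finite set $S$ has an extension of multiplier norm at most $C$. Restricting this multiplier to $H^0$ gives
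$$(C^2-V(z)V(\zeta)^*)(k(z,\zeta)-1)\succeq0\quad\text{on }S.\tag{10}$$

Let $N=N_m$, and let $S$ consist of the $N$th roots of unity multiplied by $\varepsilon>0$. A kernel $\sum c_n(z\bar\zeta)^n$ is positive on $S$ exactly when $\sum_{n\equiv r}c_n\varepsilon^{2n}\ge0$ for each residue $r$ modulo $N$. Take
$$V(z)=B_m^{-1/2}\big(\sqrt{\kappa_j}\,z^j\big)_{0<j<N}.$$
The kernel $(1-V(z)V(\zeta)^*)k(z,\zeta)$ has constant term $1$. For $0<n<N$ its $n$th coefficient is
$$\kappa_n\Big(1-\frac{1+\rho_n/18}{B_m}\Big)>0 .$$
So $V$ is contractive on $S$ for all small $\varepsilon$.

The kernel in (10) has constant term $0$ and $N$th coefficient $\kappa_N\big(C^2-\rho_N/(18B_m)\big)$. Taking $r=0$ and letting $\varepsilon\to0$ gives $\rho_{N_m}\le18C^2B_m$. This contradicts (9) for large $m$. ∎
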